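\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\FS}{\mathrm{FS}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
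\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Semistable reduction in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective variety of dimension $d$ over a discretely valued field of mixed characteristic $(0,p)$ is, after a finite extension of the field, birational to a variety with strictly semistable reduction, provided that $p$ exceeds an explicit constant depending only on $d$. Thus de Jong's alteration can be replaced by a modification. Under the same assumption smooth rigid spaces are, after a finite extension, covered by strictly semistable affinoids. These satisfy the resolution hypothesis used by Kerz, Saito and Tamme in the $K$-theory of non-archimedean rings.
\end{abstract}

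\maketitle

\section{Introduction}

In this note we construct semistable models in mixed characteristic and in arbitrary dimension, when the residue characteristic is large compared with the dimension. We first explain how the question arises in non-archimedean $K$-theory and what is known about it. The results are stated in Subsection~\ref{intro:results}, and the method is described in Subsection~\ref{intro:method}.

\subsection{Motivation: Regular models and \textit{K}-theory}

Let $\kappa$ be a complete discretely valued field. Kerz, Saito and Tamme \cite{KST} define the analytic $K$-theory of an affinoid $\kappa$-algebra $A$. They identify it with continuous $K$-theory under the following hypothesis.
\begin{itemize}
\item[$(\dagger)_A$] For some noetherian ring of definition $A_0\subset A$, there is a regular scheme which is proper over $\Spec A_0$ and isomorphic to it over $\Spec A$.
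\end{itemize}
They verify $(\dagger)_A$ for regular $A$ in residue characteristic zero. In mixed characteristic it is a case of resolution of singularities, and the hypothesis persists in later work, see \cite[Sec.~4.4]{DYZ}. The deformation theory of $K_0$-classes, which motivates their construction, needs even better models. It has been developed for smooth ones \cite{BEK} and for semistable ones \cite{BLMP}.

Behind these hypotheses lies the semistable reduction problem. It is solved for curves \cite{DM} and in residue characteristic zero \cite{KKMS}. In general, de Jong \cite{dJ} obtains a semistable model after extending the base field and replacing the variety by an \emph{alteration}, which changes its function field. Gabber and Temkin showed that one can control the primes other than the residue characteristic $p$ in the degree of the alteration \cite{IT,Tem-tame}. It is expected that an alteration of degree one suffices, see \cite[Conj.~1.1]{ALT}, which extends a conjecture of Abramovich and Karu \cite{AK}.

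The closest earlier result is due to T.~Saito \cite{Saito}. He treats iterated fibrations in hyperbolic curves when $p$ is large compared with the types of the fibres. For a general surface this requires $p$ to be large compared with the genus of a pencil, and hence with the degree. Regular models of surfaces exist by Cossart and Piltant \cite{CP}, but they need not be semistable.

\subsection{Semistable reduction}\label{intro:results}

From now on $\kappa_0$ is a henselian discrete valuation ring with prime element $\pi$. Its fraction field $\kappa$ has characteristic zero, and its residue field $k$ is perfect of characteristic $p>0$. A flat $\kappa_0$-scheme of finite type is \emph{strictly semistable} if it is regular and its special fibre is a reduced divisor with strict normal crossings. For $d\ge1$ put
\[
c(d)=18\,(d+1)^{d-1}\,\bigl((d+2)!\bigr)^2 .
\]

\begin{thm}\label{thm:main}
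Let $\cX$ be a projective flat $\kappa_0$-scheme whose generic fibre is geometrically integral of dimension $d\ge1$, and assume $p>c(d)$. Let $U_0$ be a smooth dense open subscheme of the generic fibre, and let $S\subset U_0$ be a finite set of closed points. Then there are a finite extension $\kappa'/\kappa$, a dense open subscheme $U\subset U_0\otimes\kappa'$ containing the preimage of $S$, and a projective birational morphism
\[
\cX'\to\cX\otimes_{\kappa_0}\kappa'_0
\]
with the following properties:
\begin{itemize}
\item[(i)] $\cX'$ is strictly semistable over the ring of integers $\kappa'_0$ of $\kappa'$.
\item[(ii)] The morphism is an isomorphism over $U$, and $\cX'\setminus U$ is a divisor with strict normal crossings.
\end{itemize}
\end{thm}

The bound on $p$ does not involve the degree of $\cX$ or any other invariant apart from the dimension. For instance, the theorem applies to all surfaces once $p>31104$. As far as we know it is new for every $d\ge2$.

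Since $S$ is arbitrary, we also obtain local uniformization of rigid spaces.

\begin{thm}\label{thm:rigid}
Let $\kappa$ be complete, let $Y$ be a smooth quasi-compact rigid space over $\kappa$ of dimension at most $d$, and assume $p>c(d)$. After a finite extension of $\kappa$, the space $Y$ has a finite admissible covering by affinoids $\operatorname{Sp}A$ such that $A$ has a ring of definition which is the $\pi$-adic completion of a strictly semistable $\kappa_0$-algebra. In particular, each of these $A$ satisfies $(\dagger)_A$.
\end{thm}

Hartl \cite{Hartl} and Temkin \cite{Tem-alt} proved this, for all $p$, with an \'etale covering in place of the open one.

\begin{rmk}
Theorem~\ref{thm:main} is semistable reduction in the birational sense of \cite{AK,ALT}. The generic fibre is modified outside $U$, and we do not prove that a smooth generic fibre can be left unchanged. Accordingly we obtain $(\dagger)$ only locally and after extending $\kappa$. We prove nothing for small $p$ or in equal characteristic.
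\end{rmk}

\subsection{Tame projections}\label{intro:method}

Bogomolov and Pantev \cite{BP} resolve singularities in characteristic zero by presenting a variety as a branched covering of $\bP^d$ and projecting the branch divisor to $\bP^{d-1}$; compare also \cite{AdJ}. In positive residue characteristic their induction breaks down because of wild ramification. Our main observation is that wild ramification can be avoided at all valuations simultaneously.

Let $o=(0:\cdots:0:1)\in\bP^d$, and let $\rho\colon\bP^d\setminus\{o\}\to\bP^{d-1}$ be the projection from $o$. Tame morphisms are defined in Definition~\ref{def:tame}.

\begin{thm}\label{thm:tame}
Let $X$ be a smooth, projective, geometrically connected $\kappa$-scheme of dimension $d\ge1$, and assume $p>c(d)$. Let $D=D_1\cup\dots\cup D_d$, where each $D_j$ is a smooth divisor, possibly empty or disconnected. Let $S\subset X\setminus D$ be a finite set of closed points. After a finite extension of $\kappa$ there are a finite morphism $\phi\colon X\to\bP^d$ and a reduced hypersurface $B\subset\bP^d$ of degree at least $2$, not containing $o$, such that:
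\begin{itemize}
\item[(i)] $\phi$ is \'etale over $\bP^d\setminus B$, and $\phi(D)\subset B$.
\item[(ii)] Both $\phi$ and $\rho|_B\colon B\to\bP^{d-1}$ are tame.
\item[(iii)] $\phi(S)$ is disjoint from $B\cup\{o\}$, and $\rho|_B$ is \'etale over $\rho\phi(S)$.
\end{itemize}
\end{thm}

The proof starts from an idea of Mumford \cite[\S3]{Mumford}: the multiplicities of a Chow semistable variety are bounded in terms of its dimension, by about $(d+1)!$. Our $X$ need not be Chow semistable. However, the asymptotics of the Bergman kernel bound its instability in terms of $d$, by an argument taken from Zhang \cite{Zhang} and Donaldson \cite{Donaldson}. We prove a similar bound for the Hurwitz form \cite{Sturmfels}, which describes ramification; discriminants of this kind were used in stability questions by Paul \cite{Paul}.

Invariant theory then yields a model of $X$ on whose special fibre both bounds survive. This model is singular, but its local projections have bounded degree and their branch divisors have bounded multiplicity. For a general global projection it follows that all orbits of all inertia groups have at most $c(d)$ elements. A $p$-group acts trivially on such an orbit.

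\subsection{Overview of sections}

Section~\ref{sec:prelim} contains facts on local degrees and the results from logarithmic geometry that we quote. In Section~\ref{sec:forms} we estimate the weights of Chow and Hurwitz forms and choose the model. Theorem~\ref{thm:tame} is proved in Section~\ref{sec:tame}. In Section~\ref{sec:ss} we carry out the induction on the dimension and deduce Theorems~\ref{thm:main} and~\ref{thm:rigid}.

\section{Geometric preliminaries}\label{sec:prelim}

A \emph{valued field over $\kappa$} is an extension field $E$ together with a valuation ring $E_0$ which dominates $\kappa_0$. A bar over a polynomial or a section denotes reduction modulo $\pi$. When we extend $\kappa$, we keep the notation for all objects obtained by base change.

The strict henselization of $\kappa_0$ is a filtered union of finite \'etale extensions, and the data in Theorems~\ref{thm:main} and~\ref{thm:tame} descend to a finite level. We therefore assume that $k$ is algebraically closed, except in Subsections~\ref{sub:toroidal} and~\ref{sub:rigid}.

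\subsection{Local degrees}

Let $g\colon T\to T'$ be a morphism of finite type of noetherian schemes, with $T'$ regular, and let $t\in T$. If $g$ is quasi-finite at $t$, then $R=\cO^{\rm sh}_{T,t}$ is a finite module over the domain $R'=\cO^{\rm sh}_{T',g(t)}$. Its generic rank is the \emph{local degree} $\deg_tg$. If $g$ is not quasi-finite at $t$, we put $\deg_tg=\infty$.

\begin{lem}\label{lem:deg}\mbox{}
\begin{itemize}
\item[(i)] The function $t\mapsto\deg_tg$ is upper semicontinuous.
\item[(ii)] Let $a$ be a regular parameter of $T'$ at $g(t)$ which is not a zero divisor on $T$ at $t$. Then $\deg_tg$ does not change when we restrict $g$ to $\{a=0\}$.
\item[(iii)] Let $T$ be of finite type over $k$ and of pure dimension $d$. Let $t$ be a closed point, and let $g\colon T\to\A^d_k$ be quasi-finite at $t$ with $g(t)=0$. Then $\deg_tg$ is the multiplicity of the ideal $(g_1,\dots,g_d)\subset\cO_{T,t}$. If $h\colon\A^d_k\to\A^d_k$ has an isolated zero at $0$, then
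\[
\deg_t(h\circ g)=\deg_tg\cdot\dim_k\cO_{\A^d,0}/(h_1,\dots,h_d).
\]
\item[(iv)] Let $T$ and $T'$ be integral, flat and of finite type over $\kappa_0$, with generic fibres of the same dimension, and let $T$ be normal. Let $E$ be an algebraically closed valued field over $\kappa$. Fix a point of $T$ with values in the residue field of $E$, located at $t$. Then a fibre of $T(E_0)\to T'(E_0)$ contains at most $\deg_tg$ points with this reduction.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose that $n=\deg_tg$ is finite. After an \'etale base change, $T'$ is connected and some open neighbourhood of $t$ is finite over $T'$ of generic rank $n$. The local degrees at the geometric points of any of its fibres add up to $n$. This proves (i), as \'etale maps are open.

(ii) The localization of $R$ at the prime $(a)$ of $R'$ is torsion free over a discrete valuation ring. It is therefore free.

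(iii) The multiplicity of a finite module over a regular local ring is its rank. Ranks are multiplicative in towers, and $h$ is flat at $0$.

(iv) We may assume that $n=\deg_tg$ is finite, so that $g$ is dominant. As $E_0$ is strictly henselian, the points in question are homomorphisms $R\to E_0$ which agree on $R'$. The ring $R$ is a domain containing the normal domain $R'$. Hence every element of $R$ is a root of a monic polynomial of degree $n$ over $R'$. On the other hand, since $E$ has characteristic zero, any finite set of distinct homomorphisms is separated by a single element of $R$.
\end{proof}

\subsection{Tame morphisms}

Let $E$ be a valued field over $\kappa$, and extend the valuation to an algebraic closure. The inertia group of $E$ acts trivially on the residue field of that closure. The wild inertia group is its pro-$p$ Sylow subgroup.

\begin{defn}\label{def:tame}
A finite morphism $Z'\to Z$ of $\kappa$-schemes is \emph{tame} if, for every valued field $E$ over $\kappa$ and every point of $Z(E)$, the wild inertia group of $E$ acts trivially on the geometric points of the fibre.
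\end{defn}

Tameness is stable under base change and under extension of $\kappa$. It holds as soon as all orbits of all inertia groups on these fibres have fewer than $p$ elements. For an \'etale fibre and a discrete valuation, the condition is tame ramification in the usual sense, including separability of the residue field extensions.

\subsection{Toroidal compactifications}\label{sub:toroidal}

We give $\Spec\kappa_0$ the log structure defined by its closed point.

\begin{defn}
A \emph{toroidal compactification} of a smooth $\kappa$-scheme $U$ is an fs log scheme $\cX$, log smooth and projective over $\kappa_0$, whose log structure has $U$ as its locus of triviality. We do not require $U$ to be connected.
\end{defn}

Such an $\cX$ is log regular. Thus it is normal, $U$ is dense, and the log structure is $M=\cO_\cX\cap j_*\cO_U^\times$ with $M^{\rm gp}=j_*\cO_U^\times$, where $j\colon U\to\cX$ is the inclusion. See \cite[Thms.~4.1, 8.2, 11.6]{Kato} and \cite[Sec.~2]{Niziol}. We call a fractional ideal \emph{monomial} if it is locally generated by finitely many sections of $j_*\cO^\times_U$.

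The following proposition lists the results we use.

\begin{prop}\label{prop:log}
Let $\cX$ be a toroidal compactification of $U$.
\begin{itemize}
\item[(i)] For a finite extension $\kappa'/\kappa$, the normalization of $\cX\otimes\kappa'_0$ is a toroidal compactification of $U\otimes\kappa'$.
\item[(ii)] The normalized blow-up of a monomial fractional ideal is a toroidal compactification of $U$.
\item[(iii)] Let $U'\to U$ be finite, \'etale and tame. Then the normalization $\cX'$ of $\cX$ in $U'$ is a toroidal compactification of $U'$. If $U'\to U$ is a torsor under a finite group $G$, then $G$ acts tamely on $\cX'$, that is, the order of each inertia group is invertible at the corresponding point.
\item[(iv)] If a finite group $G$ acts tamely on $\cX$ over $\kappa_0$, preserves $U$ and acts freely on $U$, then $U/G$ has a toroidal compactification.
\item[(v)] After a finite extension of $\kappa$, there is a toroidal compactification $\cX'\to\cX$ of $U$ such that $\cX'$ is strictly semistable and $\cX'\setminus U$ is a divisor with strict normal crossings.
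\end{itemize}
\end{prop}

\begin{proof}
Part (i) is base change in the category of fs log schemes. In (ii) the morphism is a log blow-up, hence log \'etale \cite[Sec.~4]{Niziol}.

In (iii) the covering is tamely ramified along the vertical boundary divisors by assumption, and along the horizontal ones because $\kappa$ has characteristic zero. By the log purity theorem, $\cX'\to\cX$ is Kummer \'etale; see \cite[Thm.~3.3]{Mochizuki} and \cite[Thm.~7.6]{Illusie}. This gives both assertions.

Part (iv) is Gabber's modification theorem \cite[Exp.~VIII, Thm.~1.1, and Exp.~X, Thm.~1.1]{IT}. It provides an equivariant projective modification of $\cX$, which is an isomorphism over $U$, and whose quotient by $G$ is log smooth over $\kappa_0$ with locus of triviality $U/G$.

Part (v) is the combinatorial part of the semistable reduction theorem of \cite{KKMS}. For log smooth schemes see \cite[Sec.~1]{Saito} or \cite{ALT}. Strictness is ensured by a preliminary log blow-up which makes the log structure Zariski \cite[Sec.~5]{Niziol}.
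\end{proof}

\section{Chow forms and Hurwitz forms}\label{sec:forms}

\subsection{Basic constructions}

Let $X$ be smooth and projective of pure dimension $d$ over a field of characteristic zero. Let $L$ be a very ample line bundle and $V=H^0(X,L)$. For $f\in V^r$ we write $Z(f)\subset X$ for the zero scheme. The universal zero scheme $I_r\subset X\times V^r$ is a vector bundle over $X$.

The \emph{Chow form} $\Ch_X$ is an equation for the direct image of the cycle $[I_{d+1}]$ in $V^{d+1}$. It is homogeneous and invariant under $\SL_{d+1}$. The divisor of a norm is the direct image of the divisor. It follows that for $f\in V^d$ and $g,g'\in V$, with $Z(f)$ finite and disjoint from $Z(g')$, we have
\begin{equation}\label{eq:poisson}
\frac{\Ch_X(f,g)}{\Ch_X(f,g')}=\prod_{y\in Z(f)}\frac{g}{g'}(y),
\end{equation}
where points are counted with multiplicity.

Let $d\ge1$. On $I_d$ the expression $\Jac(f)=df_1\wedge\dots\wedge df_d$ is a section of $\omega_X\otimes L^{d}$. The \emph{Hurwitz form} $\Hu_X$ is an equation for the direct image of its divisor in $V^d$. Over the open set where $Z(f)$ is finite, $I_d\to V^d$ is finite and flat, and $\Hu_X$ is locally a unit times the norm of $\Jac$.

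For a smooth divisor $D'\subset X$ we regard $\Ch_{D'}$ as a polynomial on $V^d$, by restricting sections. It vanishes at $f$ exactly if $Z(f)$ meets $D'$. All these forms are defined up to scalars.

Let $P\ne0$ be a polynomial on $V^r$, let $s=(s_1,\dots,s_N)$ be a basis of $V$, and let $w\in\Z^N$. With indeterminates $x_{ai}$ put
\begin{equation}\label{eq:generic}
f_a=\sum_ix_{ai}\,t^{w_i}s_i\qquad(1\le a\le r).
\end{equation}
The \emph{weight} of $P$ is
\[
e_P(s,w)=\ord_tP(f_1,\dots,f_r).
\]
This definition makes sense in any characteristic, and $e_{PQ}=e_P+e_Q$. The weight is the minimum of $\ord_tP$ on $r$-tuples from the lattice spanned by the $t^{w_i}s_i$ over the ring of power series in $t$, if the field is infinite. So it depends only on the filtration $V_j=\langle s_i\mid w_i\le j\rangle$. We write $|w|=\sum w_i$, and $w\ge0$ if all $w_i\ge0$.

\subsection{Estimates in characteristic zero}

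In this subsection the base field is $\C$.

\begin{lem}\label{lem:chow}
Let $X$ be smooth and projective of pure dimension $d\ge0$, not necessarily connected, and let $H$ be ample. If $L=H^n$ with $n$ sufficiently large, then
\[
e_{\Ch_X}(s,w)\le2\,(d+1)!\,|w|
\]
for all bases $s$ and all $w\ge0$.
\end{lem}

\begin{proof}
Choose a hermitian metric on $H$ with positive Chern form $\omega$, and give $V$ the norm $\|g\|^2=\int_X|g|^2\omega^d/d!$. By Gram--Schmidt we may assume that $s$ is orthonormal. The function $\beta=\sum|s_i|^2$ does not depend on the orthonormal basis, and the pullback of the Fubini--Study form is $\omega_\FS=n\omega+dd^c\log\beta$. By the theorem of Tian, Catlin and Zelditch \cite{Zelditch}, $n^{-d}\beta\to1$ in the $C^2$-topology. So for large $n$ we have $\omega_\FS^d/\beta\le2\omega^d$, and therefore
\begin{equation}\label{eq:mass}
\int_X\frac{|s_i|^2}{\beta}\,\omega_\FS^d\le2\,d!\qquad\text{for all }i.
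\end{equation}

For $\tau\in\mathbb R^{d+1}$ let $\Theta(\tau)$ be the mean value of $\log|\Ch_X(f_1,\dots,f_{d+1})|$, where $f_a=\sum_ix_{ai}e^{-\tau_aw_i}s_i$ and the $x_{ai}$ are independent standard complex Gaussian variables. For complex $\tau$ the same expression is plurisubharmonic and independent of the imaginary part. Hence $\Theta$ is convex.

The mean of the zero cycle of $d$ Gaussian sections is $\omega_\FS^d$. So \eqref{eq:poisson} gives
\[
\Theta(0,\dots,0,\sigma)-\Theta(0)=\frac12\int_X\log\frac{\sum_ie^{-2\sigma w_i}|s_i|^2}{\beta}\;\omega_\FS^d ,
\]
and the same holds in the other variables. Thus all partial derivatives of $\Theta$ at $0$ exist and equal $-\sum_iw_i\int_X|s_i|^2\beta^{-1}\omega_\FS^d$. Being convex, $\Theta$ is then differentiable at $0$.

On polynomials of a fixed degree, the Gaussian mean of the logarithm differs from the logarithm of a norm by a bounded amount. Hence $\Theta(\sigma,\dots,\sigma)=-e_{\Ch_X}(s,w)\,\sigma+O(1)$ as $\sigma\to\infty$. By convexity this slope is at least the derivative at $\sigma=0$, that is,
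\[
e_{\Ch_X}(s,w)\le(d+1)\sum_iw_i\int_X\frac{|s_i|^2}{\beta}\,\omega_\FS^d .
\]
We conclude by \eqref{eq:mass}.
\end{proof}

\begin{lem}\label{lem:hurwitz}
Let $X$ be smooth, projective and connected of dimension $d\ge1$, and assume that $L\otimes\omega_X^{-1}$ is globally generated. Then for all bases $s$ and all $w\ge0$,
\[
e_{\Hu_X}(s,w)\le(d+1)\,e_{\Ch_X}(s,w).
\]
\end{lem}

\begin{proof}
Let $\theta\neq0$ be a section of $L\otimes\omega_X^{-1}$. Then $\theta\Jac(f)/g^{d+1}$ is a rational function of $((y,f),g)\in I_d\times V$. Taking its norm and comparing divisors on $V^{d+1}$, we find a polynomial $Q_\theta$ on $V^d$ with
\begin{equation}\label{eq:norm}
\Hu_X(f)\,Q_\theta(f)=\Ch_X(f,g)^{d+1}\prod_{y\in Z(f)}\frac{\theta\Jac(f)}{g^{d+1}}(y).
\end{equation}
We evaluate this at $f=(f_1,\dots,f_d)$ and $g=f_{d+1}$ as in \eqref{eq:generic}, with general complex numbers $x_{ai}$. Then $\ord_t\Ch_X(f,g)=e_{\Ch_X}(s,w)$, while the order of the left-hand side is at least $e_{\Hu_X}(s,w)$. So it suffices to show that, for a suitable $\theta$, each factor of the product has order at most $0$.

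The sections $t^{w_i}s_i$ embed $X\otimes\C((t))$ into projective space. Let $\cM$ be the normalization of the closure over $\C[[t^{1/r}]]$, where $r$ is chosen so that the special fibre $\cM_0$ is reduced. There is a dense open subset of $\cM_0$ along which $\cM$ is smooth and the rational map $\cM\dashrightarrow X$ is defined. By Bertini's theorem in characteristic zero, $f_1,\dots,f_d$ cut out on $\cM_0$ finitely many reduced points of this subset, and $g$ vanishes at none of them. So $Z(f)$ consists of sections $y$ of $\cM$, along which $f_1/g,\dots,f_d/g$ are \'etale coordinates.

Let $y(0)\in X$ be the image of the closed point of $y$. Choose $\theta$ such that it does not vanish at any $y(0)$. Let $\xi$ be a generator of $\omega_X$ at $y(0)$. Its pullback to $\cM$ is a regular function times $d(f_1/g)\wedge\dots\wedge d(f_d/g)$, and at $y$ the latter form equals $\Jac(f)/g^d$. Hence $\Jac(f)/(g^d\xi)$ has order at most $0$ at $y$. The section $\theta\xi$ generates $L$ at $y(0)$, and $g\in V[t]$ because $w\ge0$. Hence $\theta\xi/g$ also has order at most $0$ at $y$. The factor in \eqref{eq:norm} is the product of these two.
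\end{proof}

\subsection{Choice of a lattice}

We return to the base field $\kappa$. The following lemma is standard, compare \cite[Lem.~5.3]{Mumford}.

\begin{lem}\label{lem:git}
Let $\SL_N$ act linearly on a finite free $\kappa_0$-module $F$, and let $v\in F\otimes\kappa$ be semistable. After a finite extension of $\kappa$, there is $g\in\SL_N(\kappa)$ such that some scalar multiple of the translate $v^g$ lies in $F$ and its reduction is not sent to $0$ in the limit by any one-parameter subgroup of $\SL_N$ over $k$.
\end{lem}

\begin{proof}
Let $Z\subset\bP(F)$ be the closure of the orbit of the line through $v$. It is integral and flat over $\kappa_0$. Let $\Gamma$ be its homogeneous coordinate ring. The ring of invariants $\Gamma'$ is finitely generated by Seshadri's theorem \cite[Thm.~2]{Seshadri}. The proper $\kappa_0$-scheme $\Proj\Gamma'$ has a non-empty generic fibre, hence a non-empty special fibre. As $\Gamma'\cap\pi\Gamma=\pi\Gamma'$, some homogeneous invariant of positive degree does not vanish at some point $z\in Z(k)$. No one-parameter subgroup sends a vector over $z$ to $0$. After a finite extension, $z$ is the reduction of a $\kappa_0$-point of $Z$ whose generic point lies in the orbit, and this point is a translate of $v$.
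\end{proof}

From now on we write
\[
\gamma=3\,(d+2)!,\qquad\text{so that}\qquad c(d)=2\gamma^2(d+1)^{d-1}.
\]

\begin{prop}\label{prop:lattice}
Let $X$ and $D_1,\dots,D_d$ be as in Theorem~\ref{thm:tame}. There are a very ample line bundle $L$ and, after a finite extension of $\kappa$, a lattice $\Lambda\subset V=H^0(X,L)$ with the following property. Scale the forms $\Ch_X$, $\Hu_X$, $\Ch_{D_j}$ so that they are integral on $\Lambda$ with non-zero reduction, and put
\[
P(f_1,\dots,f_{d+1})=\Ch_X(f_1,\dots,f_{d+1})\cdot\Bigl(\Hu_X\prod_j\Ch_{D_j}\Bigr)(f_1,\dots,f_d).
\]
Then $e_{\bar P}(s,(1,0,\dots,0))\le\gamma$ for every basis $s$ of $\Lambda\otimes k$.
\end{prop}

\begin{proof}
The scheme $X$, the $D_j$ and an ample line bundle $H$ are defined over a finitely generated subfield of $\kappa$, which we embed into $\C$. Take $L=H^n$ with $n$ so large that Lemma~\ref{lem:chow} applies to $X$ and to all $D_j$, that Lemma~\ref{lem:hurwitz} applies, and that all maps $V\to H^0(D_j,L)$ are surjective. A filtration of $V$ with weights $w\ge0$ induces a filtration of $H^0(D_j,L)$ whose weights are a subfamily of $w$. So over $\C$ we obtain, for all $s$ and all $w\ge0$,
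\begin{equation}\label{eq:bound}
e_P(s,w)\le\bigl(2\,(d+2)!+2d\cdot d!\bigr)|w|\le(\gamma-1)|w|.
\end{equation}
Let $N=\dim V$ and $\delta=\deg P$. The case $w=(1,\dots,1)$ shows that $a=\gamma N-\delta$ is positive.

Fix a basis of $V$. Let $\SL_N$ act by substitution on the module $F_1$ of forms of degree $\delta$ on $(\kappa_0^N)^{d+1}$, and by right multiplication on $\Mat_N(\kappa_0)$. We consider
\[
v=P\otimes1^{\otimes a}\in\bigl(F_1\otimes\Mat_N^{\otimes a}\bigr)\otimes\kappa .
\]
For non-zero $Q$ and $A$, and for $w$ with $|w|=0$, the translate of $Q\otimes A^{\otimes a}$ by $\operatorname{diag}(t^{w_i})$ has order
\begin{equation}\label{eq:HM}
e_Q(w)+a\min\{w_i\mid\text{the $i$-th column of $A$ is non-zero}\}
\end{equation}
in $t$. Here $e_Q(w)$ refers to the standard basis.

For a translate of $v$ the matrix $A$ is invertible. Put $\mu=\min_iw_i$ and apply \eqref{eq:bound} to $w-(\mu,\dots,\mu)$. This gives $e_Q(w)-\delta\mu\le-\gamma N\mu$, so \eqref{eq:HM} is at most $0$. By the Hilbert--Mumford criterion $v$ is semistable over $\C$. Since this means that some invariant does not vanish at $v$, it also holds over $\kappa$.

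Let $g$ be given by Lemma~\ref{lem:git}, and let $\Lambda$ be spanned by the basis obtained by applying $g$. The reduction in that lemma has the form $\bar P\otimes\bar A^{\otimes a}$ with $\bar A\ne0$. For all its translates and all $w$ with $|w|=0$, the number \eqref{eq:HM} is at most $0$. Taking $w=(N-1,-1,\dots,-1)$, we obtain
\[
N\,e_{\bar P}(s,(1,0,\dots,0))-\delta-a\le0
\]
for every basis $s$. This is the assertion.
\end{proof}

\section{Tame projections}\label{sec:tame}

In this section $X$, $D$ and $S$ are as in Theorem~\ref{thm:tame}, and $p>c(d)$. Choose $L$ and $\Lambda$ as in Proposition~\ref{prop:lattice}. The lattice $\Lambda$ is the module of linear forms on a projective space over $\kappa_0$ whose generic fibre contains $X$. Let $\cY$ be the normalization of the closure of $X$. After a further finite extension of $\kappa$ its special fibre $\cY_k$ is reduced, see \cite{Epp} and \cite[Lem.~2.13]{dJ}. It has pure dimension $d$.

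\subsection{Local structure of the model}

For a tuple of functions $h=(h_1,\dots,h_d)$ we write $dh=dh_1\wedge\dots\wedge dh_d$.

\begin{prop}\label{prop:chart}
Every closed point of $\cY_k$ has an affine open neighbourhood $\cV\subset\cY$ for which there exist $u_0,\dots,u_d\in\Lambda$, a polynomial $b\in\kappa_0[t_1,\dots,t_d]$ and an $\cO_\cV$-linear map
\[
J\colon\Omega^d_{\cV/\kappa_0}\to\cO_\cV
\]
with the following properties:
\begin{itemize}
\item[(i)] $u_0$ has no zero on $\cV$, and $\psi=(u_1/u_0,\dots,u_d/u_0)\colon\cV\to\A^d_{\kappa_0}$ has local degree at most $\gamma$ at every point.
\item[(ii)] $\bar b$ has order at most $\gamma$ at the image of every closed point of $\cV_k$.
\item[(iii)] $J(d\psi)=\psi^*b$, and all functions in the image of $J$ vanish on $D\cap\cV$.
\end{itemize}
\end{prop}

\begin{proof}
Let $y$ be the given point, and let $W\subset\Lambda\otimes k$ be the hyperplane of sections vanishing at $y$. Choose $u_0\in\Lambda$ such that $\bar u_0$ vanishes neither at $y$ nor on any component of $\cY_k$. Choose $u_1,\dots,u_{d+1}\in\Lambda$ whose reductions are general elements of $W$. Since $W$ has no base point on the zero locus of $\bar u_0$, the sections $u_0,\dots,u_d$ have no common zero on $\cY$. So they define a finite morphism $\psi\colon\{u_0\ne0\}\to\A^d_{\kappa_0}$, which maps $y$ to the origin of the special fibre. Put
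\begin{align*}
F&=\Ch_X(u_1-t_1u_0,\dots,u_{d+1}-t_{d+1}u_0),\\
b&=\Bigl(\Hu_X\prod_j\Ch_{D_j}\Bigr)(u_1-t_1u_0,\dots,u_d-t_du_0).
\end{align*}
Apply Proposition~\ref{prop:lattice} to a basis consisting of $\bar u_0$ and a basis of $W$. As the $\bar u_i$ are general, it says that $\bar F\bar b$ has order at most $\gamma$ at the origin. In particular this holds for $\bar b$ and for $\bar F$.

Acting on $(\bar u_1,\dots,\bar u_{d+1})$ by $\SL_{d+1}$ changes $\bar F$ by the corresponding linear substitution. So for a general choice even $\bar F(0,\dots,0,t_{d+1})$ has order at most $\gamma$. By \eqref{eq:poisson}, $F$ is a constant times the characteristic polynomial $\chi$ of the function $z=u_{d+1}/u_0$ with respect to $\psi$, in the variable $t_{d+1}$. The polynomial $\chi$ is monic with coefficients in $\kappa_0[t_1,\dots,t_d]$. Since $F$ is integral and $\bar F\neq0$, the constant is a unit. Decomposing $\psi$ over the henselization at the origin gives
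\[
\bar\chi(0,\dots,0,t_{d+1})=\prod_{\psi(y')=\psi(y)}\bigl(t_{d+1}-z(y')\bigr)^{\deg_{y'}\psi}.
\]
As $z(y)=0$, we conclude that $\deg_y\psi\le\gamma$. By semicontinuity, (i) and (ii) hold on some affine neighbourhood $\cV$ of $y$.

We define $J(\omega)=\psi^*b\cdot\omega/d\psi$. Since $\cV$ is normal, it suffices to check that $J(\omega)$ is regular in codimension one.

Let $\eta$ be a generic point of $\cV_k$. Then $\pi$ is a prime element at both $\eta$ and $\psi(\eta)$, because $\cY_k$ is reduced. So $\deg_\eta\psi$ is the inseparable degree of the residue field extension. It is a power of $p$ and at most $\gamma<p$. Hence $\psi$ is \'etale at $\eta$, and $d\psi$ generates $\Omega^d$ there.

On the generic fibre, $\psi$ is the pullback of $I_d\to V^d$ along the map $t\mapsto(u_i-t_iu_0)_i$. Therefore the Hurwitz factor of $b$ is locally a unit times the norm of the Jacobian of $\psi$. A function divides its norm, so the pullback of this factor, divided by $d\psi$, is a regular section of $\omega_X^{-1}$. The pullback of the remaining factor of $b$ vanishes on $D$. This proves that $J$ is regular and satisfies (iii).
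\end{proof}

We fix finitely many such \emph{charts} $\cV$ covering $\cY_k$. We also write $J$ for the induced map on $\cV_k$.

\subsection{General projections}

Let $\mathcal F$ be the affine space of tuples $f=(f_0,\dots,f_d)$ in $\Sym^m(\Lambda\otimes k)$. Given a chart $\cV$ and an index $0\le j\le d$, we consider on $\cV_k\cap\{f_j\ne0\}$ the two maps to $\A^d_k$ given by
\begin{equation}\label{eq:h}
h=(h_1,\dots,h_d)=(f_i/f_j)_{i\ne j},\qquad h^*=(h_1,\dots,h_{d-1},J(dh)).
\end{equation}
The indices $i$ are taken in increasing order.

\begin{prop}\label{prop:general}
Let $m$ be sufficiently large and $f\in\mathcal F$ general. Then $f_0,\dots,f_d$ have no common zero on $\cY_k$. Moreover, for every chart $\cV$, every $j$, and every closed point $y\in\cV_k$ with $f_j(y)\ne0$:
\begin{itemize}
\item[(i)] $\deg_yh\le c(d)$.
\item[(ii)] If $J(dh)$ vanishes at $y$, then $\deg_yh^*\le c(d)$.
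\item[(iii)] If $j=d$ and $h(y)=0$, then $J(dh)$ does not vanish at $y$.
\end{itemize}
\end{prop}

\begin{proof}
The first assertion is clear, as $\dim\cY_k=d$. Fix $\cV$ and $j$, and let $\Omega\subset\cV_k\times\mathcal F$ be the open set where $f_j(y)\neq0$. We show that each condition fails only on a closed subset of $\Omega$ of dimension less than $\dim\mathcal F$.

We start with (iii). For fixed $y$ the equations $f_0(y)=\dots=f_{d-1}(y)=0$ define a linear subspace of codimension $d$ in $\mathcal F$. This settles the points $y$ where $\psi^*\bar b$ vanishes, since they form a set of dimension at most $d-1$. For any other $y$, the subspace contains a tuple with $h=\psi-\psi(y)$, for which $J(dh)$ does not vanish at $y$. So the failure of (iii) has codimension at least $d+1$.

We turn to (i) and (ii). Apply Lemma~\ref{lem:deg}(i) and (ii) to the morphisms $\Omega\to\A^d_k\times\mathcal F$ which send $(y,f)$ to $(h(y),f)$ and to $(h^*(y),f)$. It follows that the set where (i) or (ii) fails is closed. Fix $y$ and $f_j$. The corresponding fibre of this set is a closed cone $Z$ in the space of tuples $(f_i)_{i\ne j}$. It suffices to prove that $Z$ has codimension at least $d+1$. For this we construct a linear subspace of dimension $d+1$ which meets $Z$ only in $0$.

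Translate the coordinates $t_i$ so that $\psi(y)=0$. After a general linear change of these coordinates, the initial form of $\bar b$ does not vanish at any of the finitely many points $(\zeta_1,\dots,\zeta_{d-1},1)$, where the $\zeta_i$ are roots of unity of order at most $d+1$. We regard polynomials in the $t_i$ as functions on $\cV_k$ by means of $\psi$. For a tuple $q$ of such polynomials, $J(dq)$ is a fixed non-zero constant times $\bar b\det(\partial q_i/\partial t_l)$. Let $\mathcal E$ be the vector space with basis
\[
q^{(a)}=(t_1^a-t_d^a,\ \dots,\ t_{d-1}^a-t_d^a,\ t_d^a),\qquad1\le a\le d+1 .
\]
The Jacobian determinant of $q^{(a)}$ is $a^d(t_1\cdots t_d)^{a-1}$, and $a$ is invertible in $k$.

Let $0\neq q\in\mathcal E$, and let $q^{(a)}$ be the first basis vector occurring in $q$. Consider the ideals
\[
\mathfrak a_1(q)=(q_1,\dots,q_d),\qquad\mathfrak a_2(q)=(q_1,\dots,q_{d-1},J(dq))
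\]
of $\cO_{\A^d,0}$. The initial forms of $q_1,\dots,q_{d-1}$ cut out the lines $t_i=\zeta_it_d$ with $\zeta_i^a=1$. The initial forms of $q_d$ and of $J(dq)$ vanish identically on none of these lines. Hence the colengths of the two ideals are the products of the degrees of the initial forms, namely
\[
a^d\qquad\text{and}\qquad a^{d-1}\bigl(\ord_0\bar b+d(a-1)\bigr).
\]
Both are at most $2\gamma(d+1)^{d-1}=c(d)/\gamma$.

Let $R=\cO_{\cV_k,y}$, with maximal ideal $\fm$, and let $\fq=(t_1,\dots,t_d)R$. The ideals $\mathfrak a_1(q)R$ and $\mathfrak a_2(q)R$ contain $\fq^{c(d)}$. By Lemma~\ref{lem:deg}(ii) and (iii), each is either the unit ideal or has multiplicity at most $\gamma\cdot c(d)/\gamma=c(d)$. Now let $h\in R^d$ be congruent to $q$ modulo $\fq^{c(d)+2}$. The Leibniz rule gives $J(dh)\equiv J(dq)$ modulo $\fq^{c(d)+1}$. By Nakayama's lemma the components of $h$ generate $\mathfrak a_1(q)R$, and those of $h^*$ generate $\mathfrak a_2(q)R$. So $h$ satisfies (i) and (ii).

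The fibres of the quasi-finite morphisms $\psi$ have bounded length. We may therefore take $m$ so large, independently of $\cV$ and $y$, that $\fm^{m+1}\subset\fq^{c(d)+2}$. For $q\in\mathcal E$, the products $q_l\cdot f_j/\bar u_0^m$ are polynomial functions on the affine space $\{\bar u_0\ne0\}$ inside the ambient projective space. Their Taylor polynomials of degree $m$ at the image of $y$ are of the form $f_i/\bar u_0^m$, for a tuple $(f_i)_{i\ne j}$ which depends linearly on $q$. The associated $h$ is congruent to $q$ modulo $\fq^{c(d)+2}$. So this tuple lies outside $Z$ if $q\neq0$. As $0\in Z$, the linear map is injective, and its image is the required subspace.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tame}}

We may assume that $S$ consists of rational points. Fix $m\ge2$ and a tuple as in Proposition~\ref{prop:general}, and lift it to a tuple $f$ in $\Sym^m\Lambda$. It defines a finite morphism
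\[
\phi=(f_0:\dots:f_d)\colon\cY\to\bP^d_{\kappa_0}
\]
of degree at least $2$. Let $T\subset X$ be the union of $D$ and the ramification divisor of $\phi|_X$, and put $B=\phi(T)$. Then (i) holds. The degree of $B$ is at least $2$, since affine space in characteristic zero is geometrically simply connected.

Define $h$ and $h^*$ on $\cV\cap\{f_j\neq0\}$ by the formulas \eqref{eq:h}. The function $J(dh)$ vanishes where $dh$ does, and it vanishes on $D$. So it vanishes on the closure $\overline T$ of $T$ in $\cY$. By Proposition~\ref{prop:general}(iii), $\overline T$ does not meet $\{f_0=\dots=f_{d-1}=0\}$ in the special fibre. By properness it does not meet this set at all. In particular $o\notin B$.

We prove (ii). By Lemma~\ref{lem:deg}(i) and (ii), the bounds of Proposition~\ref{prop:general} hold for the lifted maps: $\deg_yh\le c(d)$ at all points $y$ of the special fibre of $\cV\cap\{f_j\ne0\}$, closed or not, and $\deg_yh^*\le c(d)$ at those which lie in $\overline T$.

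Let $E$ be a valued field over $\kappa$, with algebraic closure $E'$. Every point $\xi\in X(E')$ extends to $\cY(E'_0)$. All points in the orbit of $\xi$ under the inertia group of $E$ have the same reduction. Let $y\in\cY_k$ be the point at which this reduction is located.

If $\phi(\xi)$ is $E$-rational, the orbit lies in one fibre of $h$. By Lemma~\ref{lem:deg}(iv) it has at most $c(d)<p$ elements. So $\phi$ is tame.

Now suppose that $\xi\in T(E')$ and that $\rho\phi(\xi)$ is $E$-rational. Then $y\in\overline T$, so $f_j(y)\ne0$ for some $j\le d-1$. For this $j$ the functions $h_1,\dots,h_{d-1}$ are the affine coordinates of $\rho\phi$, and $J(dh)$ vanishes on $T$. So the orbit lies in one fibre of $h^*$, and again it has at most $c(d)$ elements. Hence $T\to\bP^{d-1}$ is tame. As $T\to B$ is surjective, $\rho|_B$ is tame too.

All of this holds for every lift $f$, and we use this freedom to achieve (iii). The lifts are Zariski dense among the tuples over $\kappa$. By Bertini's theorem, a general linear section of codimension $d$ through $s\in S$ is smooth and disjoint from $D$. So we can choose $f$ with $\phi(S)\cap B=\emptyset$. Next we apply to $f$ a matrix in $\GL_{d+1}(\kappa_0)$ congruent to the identity. Relative to $B$ and $\phi(S)$, this moves $o$ through a Zariski dense set. In characteristic zero a general line through $\phi(s)$ meets $B$ transversally at smooth points. So we can arrange that $o\notin\phi(S)$ and that the fibres of $\rho|_B$ over $\rho\phi(S)$ are reduced. Since $\rho|_B$ is finite and flat, this gives (iii). \qed

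\section{Semistable reduction}\label{sec:ss}

\subsection{Induction on the dimension}

\begin{thm}\label{thm:toroidal}
Let $U_0$ be a smooth, quasi-projective, geometrically connected $\kappa$-scheme of dimension $d$, and let $S\subset U_0$ be a finite set of closed points. Assume that $d=0$ or $p>c(d)$. After a finite extension of $\kappa$, some dense open subscheme $U\subset U_0$ containing $S$ has a toroidal compactification.
\end{thm}

\begin{proof}
The case $d=0$ is trivial, so let $d\geq1$. By Hironaka's theorem \cite{Hironaka}, $U_0$ is the complement of a strict normal crossings divisor $D$ in a smooth projective scheme $X$. Blow up the strata of $D$ in order of increasing dimension. The new boundary components which arise from strata of the same dimension are disjoint. So we may assume that $D$ is a union of $d$ smooth divisors. Let $\phi$ and $B$ be as in Theorem~\ref{thm:tame}.

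\smallskip
\emph{Step 1: The base.}
The blow-up $Q$ of $\bP^d$ at $o$ is a $\bP^1$-bundle over $\bP^{d-1}$. Let $\Sigma\subset Q$ be the disjoint union of $B$ and the exceptional section. The morphism $\Sigma\to\bP^{d-1}$ is finite and tame, of degree $n\ge3$. It is \'etale over a dense open set containing $\rho\phi(S)$. The function $c$ is increasing, so we can apply the induction hypothesis. After extending $\kappa$, we find a dense open subset $W\subset\bP^{d-1}$ which contains $\rho\phi(S)$, over which $\Sigma$ is \'etale, and which has a toroidal compactification $\cW$.

Let $G$ be the symmetric group on $n$ letters, and let $W_1\to W$ be the $G$-torsor of orderings of the fibres of $\Sigma$. It is tame. By Proposition~\ref{prop:log}(iii), the normalization $\cW_1$ of $\cW$ in $W_1$ is a toroidal compactification of $W_1$ on which $G$ acts tamely.

\smallskip
\emph{Step 2: The family of pointed lines.}
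Over $W_1$, the pair $(Q,\Sigma)$ is a family of smooth $n$-pointed curves of genus zero. It defines an equivariant morphism $W_1\to M_{0,n}$. The cross ratios $\lambda$ of the marked points are units on $W_1$ and are permuted by $G$. Let $\cW_2\to\cW_1$ be the normalized blow-up of the product of the monomial fractional ideals $(1,\lambda)$. By Proposition~\ref{prop:log}(ii) it is an equivariant toroidal compactification of $W_1$. Each $\lambda$ extends to a morphism $\cW_2\to\bP^1$.

The cross ratios embed $\overline M_{0,n}$ as a closed subscheme into a product of projective lines over $\Z$, see \cite{GHP}. So we obtain an equivariant morphism $\cW_2\to\overline M_{0,n}$. It is a morphism of log schemes for the log structure given by the boundary. The universal curve $\overline M_{0,n+1}\to\overline M_{0,n}$ is projective and log smooth, by its local description in \cite{Knudsen}. Its pullback $\cC\to\cW_2$ in the category of fs log schemes is therefore an equivariant toroidal compactification of
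\[
C=(Q\setminus\Sigma)|_W\times_WW_1 .
\]
Here $G$ acts on $C$ through the second factor.

\smallskip
\emph{Step 3: The covering and the quotient.}
Note that $Q\setminus\Sigma=\bP^d\setminus(B\cup\{o\})$. Let $U\subset X$ be the preimage of $(Q\setminus\Sigma)|_W$ under $\phi$. Then $S\subset U\subset U_0$ by Theorem~\ref{thm:tame}(i) and (iii). The morphism
\[
U_1=U\times_WW_1\to C
\]
is a base change of $\phi$, and it is finite, \'etale and tame. By Proposition~\ref{prop:log}(iii), the normalization $\cX_1$ of $\cC$ in $U_1$ is a toroidal compactification of $U_1$. The group $G$ acts on $\cX_1$, and it acts freely on $U_1$. The action is tame because $\cX_1$ maps equivariantly to $\cW_1$. By Proposition~\ref{prop:log}(iv), $U=U_1/G$ has a toroidal compactification.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $S$ is non-empty. Embed $\cX$ into some $\bP^r_{\kappa_0}$. Since $\GL_{r+1}(\kappa_0)$ is Zariski dense in $\GL_{r+1}$, we can choose homogeneous coordinates $x_0,\dots,x_r$ over $\kappa_0$ none of which vanishes at a point of $S$. Shrink $U_0$ so that no $x_i$ has a zero on it.

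By Theorem~\ref{thm:toroidal}, after extending $\kappa$, a dense open $U\subset U_0$ containing $S$ has a toroidal compactification. The functions $x_i/x_0$ generate a monomial fractional ideal on it. After blowing up this ideal as in Proposition~\ref{prop:log}(ii), the inclusion of $U$ extends to a morphism to $\bP^r_{\kappa_0}$, which factors through $\cX$. Now apply Proposition~\ref{prop:log}(v). We obtain a projective morphism $\cX'\to\cX$ with $\cX'$ strictly semistable, and $\cX'\setminus U$ is a divisor with strict normal crossings.

Finally, $U$ is dense in its preimage in $\cX'$. It is also closed there, being the image of a section of a separated morphism. So the morphism is an isomorphism over $U$. \qed

\subsection{Rigid spaces}\label{sub:rigid}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Call an open subspace of $Y$ \emph{toroidal} if it is isomorphic to the rigid generic fibre of the $\pi$-adic completion of an open subscheme $\cV$ of a toroidal compactification of some $U$, with $\cV\otimes\kappa\subset U$. This property persists under finite extensions of $\kappa$. The rigid generic fibre does not change if we pass to a toroidal compactification of $U$ dominating the given one and replace $\cV$ by its preimage.

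It suffices to cover $Y$, after a finite extension, by finitely many toroidal subspaces. Indeed, we can then apply Proposition~\ref{prop:log}(v) to the disjoint union of the compactifications, and cover the resulting schemes $\cV$ by affine open subsets. The completed coordinate rings of these are regular and noetherian, so $(\dagger)$ holds with the identity morphism.

We may assume that $Y$ is affinoid. By Elkik's theorem \cite[Thm.~7]{Elkik}, it is the rigid generic fibre of the completion of a flat $\kappa_0$-algebra $R$ of finite type with $R[1/\pi]$ smooth. After extending $\kappa$, normalizing $R$ and passing to a factor, we may assume that $U_0=\Spec R[1/\pi]$ is geometrically connected of dimension at most $d$. The case of dimension zero is trivial. Let $\cX$ be a projective closure of $\Spec R$.

Apply Theorem~\ref{thm:main} with $S$ any single closed point of $U_0$. Over an algebraic closure of $\kappa$, finitely many of the resulting open sets cover $U_0$. After a finite extension we thus have, by Proposition~\ref{prop:log}(i), a finite open covering $U_0=\bigcup U_i$ and toroidal compactifications $\cX_i\to\cX$ of the $U_i$. On $\cX_i$ there is an invertible monomial ideal $\mathcal I_i$ whose zero locus in the generic fibre is the complement of $U_i$. It is the pullback of the ideal of the horizontal boundary of the semistable model.

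For $n\ge1$ consider the normalized blow-up of $\mathcal I_i+(\pi^n)$. Let $\cV_{i,n}$ be its open part which lies over $\Spec R$ and on which the pullback of this ideal is generated by $\mathcal I_i$. Then $\cV_{i,n}\otimes\kappa\subset U_i$, and the associated toroidal subspace is
\[
Y_{i,n}=\{y\in Y\cap U_i^{\rm an}\ :\ |\mathcal I_i(y)|\ge|\pi|^n\}.
\]
By the maximum principle, the $Y_{i,n}$ with fixed $i$ form an admissible covering of $Y\cap U_i^{\rm an}$. Since $Y$ is quasi-compact, it is covered by finitely many $Y_{i,n}$.
\end{proof}

\end{document}
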